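\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hcentering]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{plain}
\newtheorem{manualinner}{Theorem}
\newenvironment{manualtheorem}[1]{\renewcommand\themanualinner{#1}\manualinner}{\endmanualinner}

\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Nset}{\mathbb{N}}
\newcommand{\Bset}{\mathbb{B}}
\newcommand{\Sset}{\mathbb{S}}
\newcommand{\Tset}{\mathbb{T}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
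\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Deriv}{\mathrm{D}}
\newcommand{\Erel}{\mathcal{E}_{\mathrm{rel}}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\title[Weak approximation and the fundamental group]{The weak approximation of Sobolev mappings into manifolds with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m>p\ge2$ be integers and let $G$ be a nonpositively curved group of finite Nagata dimension.
Smooth maps are shown to be sequentially weakly dense in $W^{1,p}(\Bset^m,\cN)$, for every compact manifold $\cN$ with fundamental group $G$ and $(p-1)$-connected universal covering, if and only if $G$ has no flat of dimension $p+1$.
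In that case the weak limits of smooth maps are characterised on every compact domain, as conjectured by Hang and Lin.
In particular, for the Dirichlet energy no target with a hyperbolic fundamental group has an analytical obstruction.
The approximation is built from a random representative of the fundamental cohomology class of the universal covering.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Weak density of smooth maps}
Let $\cM$ be a compact connected Riemannian manifold of dimension $m$, possibly with boundary.
By convolution, smooth functions are dense in the \emph{linear Sobolev space} $W^{1,p}(\cM,\Rset^\nu)$ for every $p\in[1,\infty)$.
Given a closed connected submanifold $\cN\subseteq\Rset^\nu$, convolution does not preserve the \emph{Sobolev space of mappings}
\[
 W^{1,p}(\cM,\cN)\coloneqq\{u\in W^{1,p}(\cM,\Rset^\nu)\mid u\in\cN\text{ almost everywhere}\}.
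\]
In fact, when $p<m$, smooth maps are strongly dense in $W^{1,p}(\Bset^m,\cN)$ only when $\pi_{\lfloor p\rfloor}(\cN)$ is trivial \cite{Bethuel1991,HangLinII}.
One then turns to the \emph{relaxed energy} \cite{BBC}
\[
 \Erel(u,\cM)\coloneqq\inf\Bigl\{\liminf_{i\to\infty}\int_{\cM}\abs{\Deriv u_i}^p \Bigm| u_i\in C^\infty(\cM,\cN)\text{ and }u_i\to u\text{ in measure}\Bigr\}
\]
and to the set $H^{1,p}_W(\cM,\cN)$ of maps for which it is finite.
The \emph{weak approximation problem} asks whether
\begin{equation}\label{eq_weak}
 H^{1,p}_W(\cM,\cN)=W^{1,p}(\cM,\cN).
\end{equation}
It differs from the strong one only when $p<m$ is an integer \cite{Bethuel1991}.
\emph{Throughout this work $p\ge 2$ is an integer.}

\medbreak

Two kinds of obstruction to \eqref{eq_weak} are known.
The first is a \emph{global topological obstruction}: the homotopy class of a map on a $(p-1)$-dimensional skeleton of $\cM$ is stable under weak convergence \cite{White}, and has thus to be the class of a continuous map on $\cM$.
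Hang and Lin conjectured that there is no other obstruction \cite[Conj.~7.1]{HangLinII}.

The second is an \emph{analytical obstruction}, which is already present on the ball.
Bethuel discovered it for $p=3$ and $\cN=\Sset^2$ \cite{Bethuel2020}.
Detaille and Van Schaftingen then showed that it occurs for every $p\ge2$ \cite{DVS}.
Their targets, such as the connected sum of tori $\Tset^{p+1}\#\Tset^{p+1}$, have an infinite fundamental group and satisfy
\begin{equation}\label{eq_connected}
 \pi_2(\cN)\simeq\dotsb\simeq\pi_{p-1}(\cN)\simeq\{0\}.
\end{equation}
The condition \eqref{eq_connected} is \emph{void for the Dirichlet energy}, that is, when $p=2$.

On the positive side, Haj\l asz proved \eqref{eq_weak} when $\cN$ is simply connected and satisfies \eqref{eq_connected} \cite{Hajlasz}.
For $p=2$, Pakzad and Rivi\`ere covered some targets that are not simply connected \cite{PR}.
When $m=p+1$, Canevari and Orlandi have described weak limits of smooth maps through their topological singularities \cite{CO}.

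\medbreak

Under the assumption \eqref{eq_connected}, the answer thus depends on the fundamental group.
For the related problem of the extension of traces, Van Schaftingen has found exactly which targets are free of obstructions \cite{VS}, and every infinite fundamental group is excluded when $2\le p<m$.
We show that the weak approximation behaves differently.
For nonpositively curved groups, \emph{the analytical obstruction comes from flats of dimension $p+1$ and from nothing else.}

Nonpositive curvature is understood in a broad sense.
We call a group $G$ \emph{bicombed} when it acts by isometries, metrically properly and coboundedly, on a complete metric space $Y$ carrying a $G$-equivariant family of constant-speed geodesics $\gamma_{xy}\colon[0,1]\to Y$ from $x$ to $y$ such that
\begin{equation}\label{eq_conical}
 d\bigl(\gamma_{xy}(t),\gamma_{x'y'}(t)\bigr)\le(1-t)\,d(x,x')+t\,d(y,y').
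\end{equation}
Its \emph{rank} is the supremum of the $n\in\Nset$ for which there are a norm on $\Rset^n$, numbers $R_i\to\infty$ and maps $f_i\colon[0,1]^n\to Y$ with
\begin{equation}\label{eq_rank}
 \lim_{i\to\infty}\ \sup_{x,y\in[0,1]^n}\bigl\lvert R_i^{-1}d(f_i(x),f_i(y))-\norm{x-y}\bigr\rvert=0.
\end{equation}
This is the asymptotic rank of $Y$ \cite[Prop.~3.1]{Wenger2011}.
If $Y$ is a proper $\mathrm{CAT}(0)$ space, it is the largest dimension of a Euclidean space isometrically embedded in $Y$ \cite{Kleiner}.
Finally, $G$ has \emph{finite Nagata dimension} (at large scales) when there are $D$ and $\kappa$ such that, for each $s\ge1$, $G$ is covered by sets of diameter at most $\kappa s$, no more than $D$ of which meet any ball of radius $s$ for the word metric.

We begin with the ball.

\begin{theorem}\label{thm_main}
Let $G$ be a bicombed group of finite Nagata dimension and let $m>p$. Then
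\[
 H^{1,p}_W(\Bset^m,\cN)=W^{1,p}(\Bset^m,\cN)
\]
for every $\cN$ satisfying \eqref{eq_connected} and $\pi_1(\cN)\simeq G$ if and only if $\rank G\le p$.\\
Moreover, for each such $\cN$ there is then a constant $C$ such that, for all $u\in W^{1,p}(\Bset^m,\cN)$,
\begin{equation}\label{eq_linear}
 \Erel(u,\Bset^m)\le C\int_{\Bset^m}\abs{\Deriv u}^p.
\end{equation}
\end{theorem}

The assumptions on $G$ hold for
\begin{itemize}
\item Gromov hyperbolic groups \cite{Lang,LS}, whose rank is at most $1$;
\item cocompact lattices in semisimple Lie groups with finite centre \cite{LS}, whose rank is the real rank;
\item Coxeter groups and right-angled Artin groups \cite{DJ,DaJ,LS}, the rank of the latter being the clique number of the defining graph;
\item mapping class groups \cite{HHP,Hume}, whose rank is the maximal rank of a free abelian subgroup \cite{BM}.
\end{itemize}
For instance, smooth maps are weakly dense in $W^{1,2}(\Bset^m,\cN)$ \emph{whenever $\pi_1(\cN)$ is hyperbolic}, or is a cocompact lattice of real rank $2$, with no further assumption on $\cN$.
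For real rank $3$ this becomes false.

\medbreak

The criterion also holds for a single target, when the fundamental group is carried by a $p$-dimensional complex.

\begin{manualtheorem}{1.1$'$}\label{thm_single}
Assume that $\cN$ satisfies \eqref{eq_connected}, that $\pi_1(\cN)$ is bicombed and has finite Nagata dimension, and that some map from $\cN$ to a finite $p$-dimensional simplicial complex induces an isomorphism of fundamental groups.
If $\cM$ is simply connected and $m>p$, then \eqref{eq_weak} holds if and only if $\rank\pi_1(\cN)\le p$.\\
Moreover, if $\rank\pi_1(\cN)>p$, then \eqref{eq_weak} fails for every $\cM$ with $m>p$.
\end{manualtheorem}

\subsection{Characterisation of weak limits on general domains}
Since $p\ge2$, each $u\in W^{1,p}(\cM,\cN)$ induces a homomorphism $u_*\colon\pi_1(\cM)\to\pi_1(\cN)$, defined up to conjugation (see Lemma~\ref{lem_lifting}).
Under \eqref{eq_connected}, the topological obstruction only involves $u_*$.

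\begin{manualtheorem}{1.1$''$}\label{thm_global}
Assume that $\cN$ satisfies \eqref{eq_connected} and that $\pi_1(\cN)$ is bicombed, has finite Nagata dimension and has rank at most $p$.
Then $u\in W^{1,p}(\cM,\cN)$ belongs to $H^{1,p}_W(\cM,\cN)$ if and only if $u_*$ is induced by a continuous map from $\cM$ to $\cN$.
\end{manualtheorem}

Within the class of groups above, the conjecture of Hang and Lin thus holds for all the targets satisfying \eqref{eq_connected} with a given fundamental group exactly when that group has rank at most $p$.

\subsection{Connected sums and three-dimensional targets}
For aspherical manifolds of dimension $p+1$, non-amenability can replace the assumptions on curvature and Nagata dimension.

\begin{theorem}\label{thm_nonamenable}
Assume that $\cN$ satisfies \eqref{eq_connected} and that a subgroup of finite index of $\pi_1(\cN)$ is the free product of a free group and of non-amenable fundamental groups of closed aspherical smooth $(p+1)$-dimensional manifolds.
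If $\cM$ is simply connected, then \eqref{eq_weak} holds.
\end{theorem}

By geometrisation and Kurosh's subgroup theorem, this applies for $p=2$ to every closed orientable three-dimensional $\cN$ with no prime summand modelled on $\Rset^3$, $\mathrm{Nil}$ or $\mathrm{Sol}$.

It also settles the direct generalisation of the example $\Tset^{p+1}\#\Tset^{p+1}$.
Let $\cN_0$ be a closed $(p+1)$-dimensional manifold of nonpositive sectional curvature, and let $\cN$ be the double of $\cN_0$ with a ball removed.
Then, for $m>p$, \emph{smooth maps are weakly dense in $W^{1,p}(\Bset^m,\cN)$ if and only if $\cN_0$ is not flat.}
Indeed, $\pi_1(\cN_0)$ is non-amenable unless $\cN_0$ is flat \cite{AB}.
In the flat case Proposition~\ref{prop_obstruction} below applies, since $\cN$ retracts onto a $p$-dimensional spine of the punctured manifold.

These results do not solve the weak approximation problem for all targets.
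We leave open the summands modelled on $\mathrm{Nil}$ and $\mathrm{Sol}$, and the need for the assumption on the Nagata dimension.
We give no positive result without \eqref{eq_connected}.

\subsection{Construction of the approximation}
Haj\l asz's method uses a contraction of the $(p-1)$-dimensional skeleton of $\cN$, whose cost on each cell is bounded by compactness.
Under \eqref{eq_connected}, the skeleton of the universal covering $X$ of $\cN$ can still be contracted in $X$.
However, the cost now grows with the distance to the base point, and the examples of \cite{DVS} show that this cannot always be avoided.

What we need is to write the homotopy class of every $p$-dimensional cycle of $X$ as a sum of bounded contributions of its simplices.
We look for a \emph{random} decomposition of this kind, bounded in expectation.
In \S\ref{sec_cocycle} we show that it tells which bubbles to insert in a Sobolev map to remove its singularities.

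The decomposition is constructed in \S\ref{sec_construction}.
In \cite{VS}, an averaging over dyadic decompositions of the domain makes the number of singular faces decay geometrically.
We average over decompositions of the \emph{target}.
When the vertices of $X$ are grouped into random clusters of size $s$, a small $(p+1)$-dimensional simplex remains nondegenerate with probability $O(s^{-(p+1)})$.
If $\rank G\le p$, the large simplex that it then spans can be refilled with volume $o(s^{p+1})$, by a theorem of Wenger \cite{Wenger2011}.
One large scale therefore gives a random contraction, which we iterate.

Absorbing an error by refilling simplices at one large scale is the mechanism of Peteranderl's linear isoperimetric inequality above the rank \cite{Pet}.
Such an inequality fills each cycle separately, whereas we need integral fillings that depend \emph{linearly} on the cycle.
For hyperbolic groups, bounded linear constructions with real coefficients go back to Mineyev \cite{Mineyev}.
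Clustering by random shifts is a standard device in computer science (see for example \cite{MPX}).

General domains are treated in \S\ref{sec_global}.
The necessity of the rank condition is proved in \S\ref{sec_necessity}, by a quantitative form of the lower semicontinuity of Jacobians in $W^{1,n-1}$ \cite{CDM,FH}.
This also gives a short proof of the obstruction of \cite{DVS} for $\Tset^{p+1}\#\Tset^{p+1}$.

\section{From a bounded cocycle to a weak approximation}\label{sec_cocycle}

\subsection{Liftings, bubbles and cocycles}
We set $G\coloneqq\pi_1(\cN)$.
The universal covering $X$ carries the lifts of the metric and of a smooth triangulation of $\cN$.
We write $X^0$ for its set of vertices, $C_q(X)$ for its integral simplicial $q$-chains, and $\abs{c}$ for the sum of the absolute values of the coefficients of a chain $c$.

\begin{lemma}\label{lem_lifting}
Let $\Omega$ be a compact connected manifold or a bounded connected Lipschitz open set, with universal covering $\widetilde\Omega$.
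Every $u\in W^{1,p}(\Omega,\cN)$ has a lifting $\tilde u\in W^{1,p}_{\mathrm{loc}}(\widetilde\Omega,X)$, unique up to the action of $G$, and thus equivariant for a homomorphism $u_*\colon\pi_1(\Omega)\to G$.
If $u_i\to u$ in measure with bounded energies, then along a subsequence the liftings can be chosen so that $\tilde u_i\to\tilde u$ in $L^p$ on bounded sets and $(u_i)_*=u_*$.
\end{lemma}

\begin{proof}
Existence and uniqueness for $p\ge2$ are proved in \cite{PR,BC}.
By the Poincar\'e inequality and the cocompactness of the action, the $\tilde u_i$ can be chosen bounded in $W^{1,p}$ on bounded sets.
By Rellich's theorem a subsequence converges to a lifting of $u$, which we may take to be $\tilde u$.
Since $G$ acts freely and properly, $(u_i)_*$ eventually agrees with $u_*$ on each of finitely many generators.
\end{proof}

We assume \eqref{eq_connected} until the end of \S\ref{sec_global}.
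Then $X$ is $(p-1)$-connected, and by the Hurewicz theorem every $p$-cycle $z$ has a class $[z]\in\pi_p(X)\simeq H_p(X)$.
For $\alpha\in\pi_p(X)$, let $\norm{\alpha}$ be the infimum of $\int_{\Rset^p}\abs{\Deriv\phi}^p$ over the Lipschitz maps $\phi\colon\Rset^p\to X$ that are constant outside a ball and represent $\alpha$.

This energy is scale invariant.
Since $p\ge2$, any path in $X$ can be run through radially on an annulus with arbitrarily small energy.
Hence $\norm{\cdot}$ is subadditive, symmetric and $G$-invariant.
For the same reason one can \emph{insert a bubble} of class $\alpha$ in a Lipschitz map on a $p$-dimensional simplex: make the map constant on a tiny interior ball, and glue there a rescaled representative of $\alpha$.
The energy increases by at most $\norm{\alpha}$, up to an arbitrarily small error.

\begin{definition}\label{def_cocycle}
A \emph{bounded random cocycle} is a random homomorphism $b\colon C_p(X)\to\pi_p(X)$ such that almost surely $b(z)=[z]$ for every cycle $z$, and such that $\Exp\norm{b(\sigma)}$ is bounded over the $p$-dimensional simplices $\sigma$ of $X$.
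\end{definition}

Each realisation of $b$ is a cocycle representing the fundamental class in $H^p(X;\pi_p(X))$.
No equivariance is required.

\begin{proposition}\label{prop_local}
If $X$ has a bounded random cocycle and $\cM$ is simply connected, then there is a constant $C$ such that $\Erel(u,\cM)\le C\int_{\cM}\abs{\Deriv u}^p$ for every $u\in W^{1,p}(\cM,\cN)$.
\end{proposition}

\subsection{Random selection}
All our averaging arguments rest on the next lemma.

\begin{lemma}\label{lem_selection}
Let $(\psi_v)$ be a countable family of nonnegative $\lambda$-Lipschitz functions on a metric space.
Assume that at each point at most $D$ of them are positive and one of them is at least $1$.
Let the $\xi_v$ be uniformly distributed in $[0,1/2]$, those with $\psi_v(x)>0$ being independent for each $x$.
Let $c(x)$ be the almost surely unique index maximising $\psi_v(x)+\xi_v$.
Then $\psi_{c(x)}(x)\ge1/2$, and
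\[
 \Prob\bigl(c(x_0),\dotsc,c(x_q)\text{ are distinct}\bigr)\le D^{q+1}\bigl(4\lambda\diam\{x_0,\dotsc,x_q\}\bigr)^q.
\]
\end{lemma}

\begin{proof}
The first assertion is immediate.
Let $\ell$ be the diameter.
We can assume that $\lambda\ell<1/2$, so that each $v_i\coloneqq c(x_i)$ satisfies $\psi_{v_i}(x_0)>0$.
By maximality at $x_0$ and at $x_i$,
\[
 0\le\bigl(\psi_{v_0}(x_0)+\xi_{v_0}\bigr)-\bigl(\psi_{v_i}(x_0)+\xi_{v_i}\bigr)\le2\lambda\ell.
\]
For fixed distinct indices $v_0,\dotsc,v_q$, these inequalities hold with probability at most $(4\lambda\ell)^q$, as one sees by conditioning on $\xi_{v_0}$.
There are at most $D^{q+1}$ choices of indices.
\end{proof}

A first example is given by the barycentric coordinates of the triangulation of $X$, multiplied by $1+\dim\cN$, which we denote by $(\psi_v)_{v\in X^0}$.
If $f$ is a continuous map from a finite complex to $X$, then on any fine enough subdivision $c\circ f$ is a simplicial approximation of $f$.
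Indeed, $\psi_{c(f(x))}\circ f$ is positive on the star of each vertex $x$.

\subsection{Removing the homotopy class on a skeleton}
By a \emph{cubical complex} we mean a finite union $K$ of closed cubes of a grid $a+\eta\Zset^\mu$ in $\Rset^\mu$, with $\mu>p$.
Its $q$-dimensional skeleton is denoted by $K^q$.

\begin{lemma}\label{lem_skeleton}
If $X$ has a bounded random cocycle, then there is a constant $C$ with the following property.
For every cubical complex $K$, every continuous $f\colon K^p\to X$ of class $C^1$ on each closed face and every $\varepsilon>0$, there is a Lipschitz map $v\colon K\to X$ such that $v=f$ on $K^{p-1}$ and
\[
 \int_{K^p}\abs{\Deriv(v|_{K^p})}^p\le C\int_{K^p}\abs{\Deriv f}^p+\varepsilon.
\]
\end{lemma}

\begin{proof}
We triangulate $K^p$ by the standard triangulation of a very fine subgrid.
Let $\phi\coloneqq c\circ f$ be the random simplicial approximation above, with the $\xi_v$ mutually independent and independent of $b$.
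For each oriented $p$-dimensional simplex $e$ we set $\alpha_e\coloneqq b(\phi_\#e)$.
By Lemma~\ref{lem_selection},
\[
 \Exp\sum_e\norm{\alpha_e}\le C\sum_e\Prob(\phi_\#e\ne0)\le C\sum_e(\diam f(e))^p.
\]
The last sum is bounded by a multiple of a Riemann sum for $\int_{K^p}\abs{\Deriv f}^p$.
We fix a realisation for which $\sum_e\norm{\alpha_e}$ does not exceed its expectation, and we insert in $f$ a bubble of class $-\alpha_e$ in each $e$.
The resulting map $v$ satisfies the estimate if the subgrid is fine enough.

The cochain $e\mapsto\alpha_e$ represents the pull-back by $f$ of the fundamental class of $X$.
The pull-back of that class by $v$ therefore vanishes.
By the Hopf--Whitney classification theorem \cite[Ch.~V]{Whitehead}, $v$ is null-homotopic on $K^p$.
It thus has a continuous extension to $K$, and hence a Lipschitz one.
\end{proof}

\subsection{From the skeleton to the domain}
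Given a bounded smooth open set $\Omega\subseteq\Rset^\mu$, let $R(\Omega)$ be the set of maps $U\in W^{1,p}(\Omega,\cN)$ that are smooth outside a relatively closed set $\Sigma$ contained in finitely many submanifolds of dimension $\mu-p-1$.
This set is strongly dense in $W^{1,p}(\Omega,\cN)$ \cite[Th.~2]{Bethuel1991}, \cite[Th.~6.1]{HangLinII}.

\begin{lemma}\label{lem_domain}
Let $U\in R(\Omega)$, let $\Omega_0\Subset\Omega$ be open and let $\Theta\in L^1(\Omega)$ satisfy $\Theta\ge\abs{\Deriv U}^p$.
Assume that for every cubical complex $K\subseteq\Omega$ with $K^p\cap\Sigma=\emptyset$ there is a Lipschitz map $v\colon K\to\cN$ such that $v=U$ on $K^{p-1}$ and $\int_{K^p}\abs{\Deriv(v|_{K^p})}^p\le\int_{K^p}\Theta$.
Then $\Erel(U,\Omega_0)\le C\int_\Omega\Theta$, where $C$ depends only on $\mu$ and $p$.
\end{lemma}

\begin{proof}
For $\eta$ small, let $K$ consist of the cubes of $a+\eta\Zset^\mu$ that meet $\overline{\Omega}_0$.
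By Fubini's theorem we can choose $a$ so that $K^p\cap\Sigma=\emptyset$ and $\eta^{\mu-p}\int_{K^p}\Theta\le C\int_\Omega\Theta$.

In coordinates in which a cube of $K$ is $[-1,1]^\mu$, let $t(x)$ be the $(\mu-p)$-th largest of the numbers $\abs{x_1},\dotsc,\abs{x_\mu}$.
For $\varepsilon\in[0,1)$, let $P_\varepsilon(x)$ be the point of the cube nearest to $x/\max(t(x),\varepsilon)$.
These maps agree on common faces.
The map $P_0$ is the usual singular retraction onto $K^p$, and a change of variables gives, for $\varphi\ge0$,
\[
 \int_K\frac{\varphi\circ P_0}{t^p}\le C\eta^{\mu-p}\int_{K^p}\varphi.
\]
Since $\abs{\Deriv P_0}\le C/t$, we get $\int_K\abs{\Deriv(v\circ P_0)}^p\le C\int_\Omega\Theta$.
Since $v=U$ on the boundary of each $p$-dimensional face, the Poincar\'e inequality gives
\[
 \int_K\abs{v\circ P_0-U\circ P_0}^p\le C\eta^p\int_\Omega\Theta.
\]
As $P_0$ moves points by at most $C\eta$ and $U$ is continuous outside $\Sigma$, it follows that $v\circ P_0\to U$ in measure on $\Omega_0$ when $\eta\to0$.

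Finally we fix $\eta$.
For $\varepsilon>0$, the map $v\circ P_\varepsilon$ is Lipschitz with constant $O(1/\varepsilon)$.
It equals $v\circ P_0$ outside the set $\{t<\varepsilon\}$, which has measure $O(\varepsilon^{p+1})$.
Hence $v\circ P_\varepsilon\to v\circ P_0$ in $W^{1,p}$ as $\varepsilon\to0$.
Lipschitz maps are strong limits of smooth maps, so the conclusion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_local}]
We embed $\cM$ in $\Rset^\mu$ with $\mu>p$.
We extend $u$ by reflection across $\partial\cM$, and then as a constant on small normal discs.
This gives a map $U$ on a smooth neighbourhood $\Omega$ that retracts by deformation onto $\cM$, with $\int_\Omega\abs{\Deriv U}^p\le C\int_{\cM}\abs{\Deriv u}^p$.

If $\Pi_x$ is the orthogonal projection onto the normal space at $x\in\cM$, then $U(x+\Pi_xh)=u(x)$ for all $h$ in a small ball of $\Rset^\mu$.
We compose smooth approximations of $U$ with the maps $x\mapsto x+\Pi_xh$ and average over $h$.
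This shows that, for a fixed $\Omega_0\Subset\Omega$,
\begin{equation}\label{eq_restriction}
 \Erel(u,\cM)\le C\,\Erel(U,\Omega_0).
\end{equation}

The relaxed energy is lower semicontinuous under convergence in measure, so it is enough to estimate the right-hand side for $U\in R(\Omega)$.
Since $\Omega$ is simply connected, $U$ lifts to $X$.
By Lemma~\ref{lem_skeleton}, we can apply Lemma~\ref{lem_domain} with $\Theta=C\abs{\Deriv U}^p+\varepsilon$ for any $\varepsilon>0$.
\end{proof}

\section{Construction of a bounded cocycle}\label{sec_construction}

\subsection{Controlled chain maps}
Let $L$ be a simplicial complex and let $\phi\colon L^0\to X^0$ send the vertices of each simplex to a set of bounded diameter.
A homomorphism $\Phi$ from chains of $L$ to chains of $X$ is \emph{controlled} over $\phi$ if there is $r$ such that, for every simplex $\tau$, one has $\abs{\Phi\tau}\le r$ and $\Phi\tau$ is supported within distance $r$ of the image under $\phi$ of the vertices of $\tau$.
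All our chain maps preserve the augmentation.

\begin{lemma}\label{lem_controlled}
The map $\phi$ extends to a controlled chain map in degrees at most $p$.
For any two chain maps $\Phi,\Phi'$ controlled over $\phi$, there is a controlled $H$ with $\Phi-\Phi'=\partial H+H\partial$ in degrees at most $p-1$.
The constants depend only on $X$ and on those of the data.

One can prescribe a controlled extension on a subcomplex, and take $H=0$ on a subcomplex where $\Phi=\Phi'$.
If $G$ acts freely on the simplices of $L$ and the data are equivariant, so is the result.
\end{lemma}

\begin{proof}
Up to the action of $G$, there are finitely many reduced cycles in $X$ with norm and diameter below a given bound.
In degrees at most $p-1$ they are boundaries, so they have fillings of bounded norm at bounded distance.
One proceeds by induction on the dimension, with one simplex per orbit in the equivariant case.
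\end{proof}

Fixing one filling for each cycle makes these constructions measurable when the data are random.

\subsection{Filling large simplices}
In this subsection and the next, $G$ is bicombed.
We fix an equivariant quasi-isometry $j\colon X^0\to Y$.

Such a group is combable, hence of type $F_\infty$ \cite{Alonso}.
The group $\cZ\subseteq C_p(X)$ of $p$-cycles is therefore a finitely generated $\Zset G$-module.
Let $\abs{\cdot}_*$ be the word norm on $\cZ$ for the translates of finitely many generators.
We have
\begin{equation}\label{eq_norms}
 \norm{[z]}\le C\abs{z}_*,
\end{equation}
and $\abs{\cdot}_*$ is bounded on the cycles of bounded norm and diameter.

An ordered family $y_0,\dotsc,y_q$ in $Y$ spans a \emph{straight simplex} $\Delta^q\to Y$, obtained by joining $y_q$ to the straight simplex of $y_0,\dotsc,y_{q-1}$ with the geodesics $\gamma$.
This is compatible with taking faces.
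By \eqref{eq_conical}, the Lipschitz constant is at most $C_q\diam\{y_0,\dotsc,y_q\}$.

Let $\cR_s$ be the Rips complex, whose simplices are the subsets of $X^0$ of diameter at most $s$.
It is finite-dimensional and locally finite, and we realise it in $\ell^2(X^0)$.

\begin{lemma}\label{lem_large}
Assume that $\rank G\le p$ and let $\varepsilon>0$.
For every large enough $s$, there is a chain map $F\colon C_q(\cR_s)\to C_q(X)$, $q\le p$, controlled over the identity, such that
\[
 \abs{F\partial\tau}_*\le\varepsilon s^{p+1}
 \qquad\text{for every $(p+1)$-dimensional simplex $\tau$ of $\cR_s$.}
\]
\end{lemma}

The control constant of $F$ may depend on $s$.
The lemma is a discrete form of the following theorem of Wenger \cite[Th.~1.2]{Wenger2011}.
Let $Y$ be a complete quasiconvex metric space with cone inequalities in dimensions $1,\dotsc,p$ and asymptotic rank at most $p$.
Then integral $p$-cycles in $Y$ of mass at most $r$, in the sense of \cite{AK}, bound integral currents of mass $o(r^{(p+1)/p})$ as $r\to\infty$.
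The cone inequalities follow from \eqref{eq_conical} \cite{Wenger2005}.

\begin{proof}[Proof of Lemma~\ref{lem_large}]
In this proof $C$, $r_0$ and $r$ do not depend on $s$.
We order $X^0$.
For each simplex $\tau$ of $\cR_s$ of dimension $q\le p+1$, let $S_\tau$ be the straight simplex spanned by the images of its vertices under $j$.
It is $Cs$-Lipschitz.

We take the edgewise subdivision of $\Delta^q$ that cuts each edge into $\lceil s\rceil$ parts, which is compatible with faces.
We send each original vertex to the corresponding vertex of $\tau$, and each new vertex $x$ to the image of $S_\tau(x)$ under a fixed coarse inverse of $j$.
This defines $Cs$-Lipschitz simplicial maps $S'_\tau\colon\Delta^q\to\cR_{r_0}$, and a chain map $F_0\colon C_q(\cR_s)\to C_q(\cR_{r_0})$.

Let $j(X^0)$ be $\rho$-dense in $Y$.
The normalised weights $(2\rho-d(y,j(z)))_+$, for $z\in X^0$, define a Lipschitz map $\Psi\colon Y\to\cR_r$ when $r\ge r_0$ is large.
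Increasing $r$, we can assume that $\Psi(S_\tau(x))$ and $S'_\tau(x)$ always lie in a common simplex of $\cR_r$.

Let $\dim\tau=p+1$.
The cycle $(S_\tau)_\#[\partial\Delta^{p+1}]$ has mass at most $Cs^p$.
By Wenger's theorem it bounds an integral current $W$ of mass $o(s^{p+1})$, uniformly in $\tau$.
We can assume that $W$ has bounded support, since by \eqref{eq_conical} the radial retraction of $Y$ onto a ball is $2$-Lipschitz.
The affine homotopy between $\Psi\circ S_\tau$ and $S'_\tau$ on $\partial\Delta^{p+1}$ has mass at most $Cs^p$.
Adding it to $\Psi_\#W$, we see that $F_0\partial\tau$ bounds an integral current of mass $o(s^{p+1})$ in a finite subcomplex of $\cR_r$.

We now use the deformation theorem in a simplicial complex, whose constant depends only on the dimension \cite{FF}, \cite[\S10.3]{Epstein}.
It gives $w\in C_{p+1}(\cR_r)$ with $\partial w=F_0\partial\tau$ and $\abs{w}=o(s^{p+1})$.

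Let $\iota\colon C_q(\cR_r)\to C_q(X)$, $q\le p$, be a controlled chain map extending the identity, and set $F\coloneqq\iota F_0$.
Then $F\partial\tau=\iota\partial w$ is a sum of $\abs{w}$ cycles of bounded norm and diameter.
Hence $\abs{F\partial\tau}_*\le C\abs{w}$.
\end{proof}

\subsection{Decay of cycles under random clustering}

\begin{proposition}\label{prop_cocycle}
If $G$ is bicombed, has finite Nagata dimension and satisfies $\rank G\le p$, then $X$ has a bounded random cocycle.
\end{proposition}

\begin{proof}
We first construct a random chain map $T\colon C_q(X)\to C_q(X)$, $q\le p$, controlled over the identity with a deterministic constant, such that
\begin{equation}\label{eq_contraction}
 \Exp\abs{Tz}_*\le\tfrac12\abs{z}_*\qquad\text{for every }z\in\cZ.
\end{equation}

We fix $r$ so large that $X\subseteq\cR_r$ and that each generator $z$ of $\cZ$ is the boundary of some $w_z\in C_{p+1}(\cR_r)$ with $\abs{w_z}\le r$.
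One can take for $w_z$ the cone over $z$ from one of its vertices.

Since $X^0$ is quasi-isometric to $G$, there are $D$ and $\kappa$ such that, for every $s\ge r$, the set $X^0$ has a covering by nonempty sets $A_v$ of diameter at most $\kappa s$, at most $D$ of which meet any ball of radius $s$.
We apply Lemma~\ref{lem_selection} to the functions $(1-\dist(\cdot,A_v)/s)_+$, with independent $\xi_v$.
We choose points $a_v\in A_v$ and set $\chi(x)\coloneqq a_{c(x)}$.

The random map $\chi$ moves points by at most $(\kappa+1)s$.
It is thus a simplicial map from $\cR_r$ to $\cR_{s'}$, with $s'\coloneqq(2\kappa+3)s$.
For every $(p+1)$-dimensional simplex $\tau$ of $\cR_r$ we have
\[
 \Prob(\chi_\#\tau\ne0)\le Cs^{-(p+1)},
\]
with $C$ independent of $s$.
Let $F$ be given by Lemma~\ref{lem_large} at the scale $s'$ and set $T\coloneqq F\chi_\#$.
For a generator $z$ we have $Tz=F\partial\chi_\#w_z$, and thus
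\[
 \Exp\abs{Tz}_*\le r\cdot Cs^{-(p+1)}\cdot\varepsilon(s')^{p+1}=Cr(2\kappa+3)^{p+1}\varepsilon.
\]
We fix $\varepsilon$ so that the right-hand side is at most $1/2$, and then $s$ large enough.
The estimate \eqref{eq_contraction} follows by subadditivity.

\medbreak

By Lemma~\ref{lem_controlled}, there is a controlled $H$ with $\id-T=\partial H+H\partial$ in degrees at most $p-1$.
On $C_p(X)$ we set $B\coloneqq\id-T-H\partial$.
For each simplex $\sigma$, the chain $B\sigma$ is a cycle of bounded norm and diameter, so $\abs{B\sigma}_*\le C$.
For each cycle $z$ we have $Bz=z-Tz$.

We take independent copies $(T_n,B_n)_{n\ge1}$ of $(T,B)$ and define
\[
 \beta\coloneqq\sum_{n=1}^\infty T_1T_2\dotsm T_{n-1}B_n\colon C_p(X)\to\cZ.
\]
By independence and \eqref{eq_contraction},
\[
 \Exp\abs{T_1\dotsm T_{n-1}B_n\sigma}_*\le C2^{-n}
 \qquad\text{and}\qquad
 \Exp\abs{T_1\dotsm T_nz}_*\le2^{-n}\abs{z}_*.
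\]
A nonzero cycle has norm at least $1$, and there are countably many simplices and cycles.
By the Borel--Cantelli lemma, almost surely, for every $\sigma$ and every $z$ both sequences of cycles vanish for large $n$.
Hence $\beta$ is well defined and $\Exp\abs{\beta\sigma}_*\le C$.
On a cycle the sum telescopes:
\[
 \beta z=\sum_{n=1}^\infty\bigl(T_1\dotsm T_{n-1}z-T_1\dotsm T_nz\bigr)=z.
\]
In view of \eqref{eq_norms}, $b(\sigma)\coloneqq[\beta\sigma]$ is a bounded random cocycle.
\end{proof}

\begin{proof}[Proof of the sufficiency in Theorems~\ref{thm_main} and \ref{thm_single}, and of \eqref{eq_linear}]
We combine Propositions~\ref{prop_local} and \ref{prop_cocycle}.
\end{proof}

\subsection{Non-amenable aspherical manifolds}
Here the cocycle is deterministic.
It comes from sending every top-dimensional simplex to infinity with bounded congestion, an idea of Block and Weinberger \cite{BW}.

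\begin{proof}[Proof of Theorem~\ref{thm_nonamenable}]
The subgroup is the fundamental group of a finite wedge of circles and of triangulated aspherical manifolds.
The universal covering $E$ of this wedge is contractible and quasi-isometric to $X$.

We consider one of the copies in $E$ of the universal covering of one of the manifolds.
Its dual graph, whose vertices are the $(p+1)$-dimensional simplices, is non-amenable.
There are thus two injections $\theta_0,\theta_1$ of the set of these simplices into itself, with disjoint images and bounded displacement \cite{CGH}.
The simplices $\theta_1^k\theta_0\tau$ are pairwise distinct as $(k,\tau)$ varies.
Joining $\tau,\theta_0\tau,\theta_1\theta_0\tau,\theta_1^2\theta_0\tau,\dotsc$ by shortest paths, we get a path from each $\tau$ to infinity.
Each $p$-dimensional simplex is crossed boundedly many times by all these paths together.

Let $h\sigma$ be the chain in which the coefficient of $\tau$ is the algebraic number of crossings of $\sigma$ by the path from $\tau$.
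With consistent orientations, $h\partial\tau=\tau$.
Doing this in the same way in all the copies of each manifold, we get $h\colon C_p(E)\to C_{p+1}(E)$ with $\abs{h\sigma}\le C$ and $h\partial=\id$.
Since $E$ is contractible, $\partial hz=z$ for every $p$-cycle $z$ of $E$.

Lemma~\ref{lem_controlled} applies to $E$ as well as to $X$.
It gives controlled chain maps $\iota'\colon C_q(X)\to C_q(E)$ and $\iota\colon C_q(E)\to C_q(X)$, $q\le p$, over coarsely inverse quasi-isometries, and a controlled homotopy $H$ between $\id$ and $\iota\iota'$.
We set
\[
 b(\sigma)\coloneqq[\sigma-\iota\iota'\sigma-H\partial\sigma]+[\iota\partial h\iota'\sigma].
\]
Then $b(z)=[z]$ on cycles.
Each $b(\sigma)$ is a sum of boundedly many classes of cycles of bounded norm and diameter, so $\norm{b(\sigma)}\le C$.
We conclude by Proposition~\ref{prop_local}.
\end{proof}

\section{Global approximation}\label{sec_global}

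When $u_*$ is nontrivial, the cocycle $b$ can only be used in local charts of the domain, since it is not equivariant.
We pay for the changes of chart with a homotopy whose size grows linearly with the distance.

Let $\cP$ be the simplicial complex with vertex set $X^0\times X^0$ whose simplices are the subsets of products of two simplices of $X$.
It has two simplicial projections $\pr_1,\pr_2$ onto $X$, and the diagonal action of $G$ is free on its simplices.

\begin{lemma}\label{lem_homotopy}
If $G$ is bicombed, then there is an equivariant $H\colon C_q(\cP)\to C_{q+1}(X)$, $q\le p-1$, such that $\partial H+H\partial=\pr_{1\#}-\pr_{2\#}$ and $\abs{H\tau}\le C(1+d(v,w))$ for every simplex $\tau$ and every vertex $(v,w)$ of $\tau$.
\end{lemma}

\begin{proof}
We run along $\gamma_{j(w)j(v)}$ at unit speed and stop at its end.
For $t\in\Nset$, we choose equivariantly a vertex $\omega_t(v,w)\in X^0$ whose image under $j$ is at bounded distance from the point reached at time $t$.
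We require that $\omega_0(v,w)=w$, and that $\omega_t(v,w)=v$ for $t\ge1+d(j(v),j(w))$.
By \eqref{eq_conical}, the images of a simplex of $\cP$ under $\omega_t$ and $\omega_{t+1}$ lie in a set of uniformly bounded diameter.

By Lemma~\ref{lem_controlled}, the $\omega_t$ extend to uniformly controlled equivariant chain maps $\Phi_t$, with $\Phi_0=\pr_{2\#}$ and with $\Phi_t=\pr_{1\#}$ on the subcomplex where $\omega_t=\pr_1$.
There are also uniformly controlled equivariant $H_t$ with $\partial H_t+H_t\partial=\Phi_{t+1}-\Phi_t$, which vanish on the subcomplex where $\omega_t=\omega_{t+1}=\pr_1$.
We take $H\coloneqq\sum_tH_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_global}]
The necessity follows from Lemma~\ref{lem_lifting}.

For the sufficiency, we extend $u$ to $\Omega$ as in the proof of Proposition~\ref{prop_local}.
By assumption, there is a smooth map $U_0\colon\overline\Omega\to\cN$ that induces the same homomorphism $\rho\colon\pi_1(\Omega)\to G$.
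We approximate the extension of $u$ strongly by maps $U\in R(\Omega)$.
By Lemma~\ref{lem_lifting}, along a subsequence they have $\rho$-equivariant liftings $\widetilde U$ for which the functions $\delta\coloneqq d(\widetilde U,\widetilde U_0)$, which are defined on $\Omega$, stay bounded in $L^p(\Omega)$.
In view of \eqref{eq_restriction}, it is enough to check the assumption of Lemma~\ref{lem_domain} for each such $U$, with
\[
 \Theta\coloneqq C\bigl(1+\delta^p+\abs{\Deriv U}^p\bigr)
\]
and $C$ independent of $U$.

Let $K$ be as in that lemma.
We triangulate $K^p$ by a very fine subgrid, and lift it to a complex $L\subseteq\widetilde\Omega$.
We use three independent random objects.

\begin{enumerate}[label=(\alph*)]
\item The first is the cocycle $b$ of Proposition~\ref{prop_cocycle}.

\item We apply Lemma~\ref{lem_selection} on $X\times X$ to the functions $\min(\psi_v(x),\psi_w(y))$, with one independent variable $\xi$ for each $G$-orbit of pairs $(v,w)$.
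This is allowed, since the indices that are active at a point lie in distinct orbits.
Composing with $(\widetilde U,\widetilde U_0)$, we get a $\rho$-equivariant simplicial map $\theta\colon L\to\cP$.
Its components $\phi$ and $\phi_0$ are simplicial approximations of $\widetilde U$ and $\widetilde U_0$.

\item We apply Lemma~\ref{lem_selection} in the same way to the lift of a fixed triangulation of $\overline\Omega$.
This assigns equivariantly to each point $x\in\widetilde\Omega$ a random vertex $i(x)$ of that triangulation.
\end{enumerate}
We fix representatives $i_0$ of the orbits of these vertices, and for $g\in\pi_1(\Omega)$ we set $b_{gi_0}\coloneqq\rho(g)\,b\,\rho(g)^{-1}$.
Each $b_i$ is a bounded random cocycle, with the same bound as $b$.
For each simplex $e$ of $L$ we choose equivariantly a vertex $x_e$ and write $b_e\coloneqq b_{i(x_e)}$.

For a $p$-dimensional simplex $e$, the chain $z_e\coloneqq\phi_\#e-\phi_{0\#}e-H\theta_\#\partial e$ is a cycle.
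The equivariant cochain $e\mapsto[z_e]$ represents the primary difference of $U$ and $U_0$ on $K^p$.
This class is the only obstruction to a homotopy between them, because $X$ is $(p-1)$-connected \cite[Ch.~VI]{Whitehead}.
We add to it the coboundary of the equivariant $(p-1)$-cochain $e'\mapsto b_{e'}(H\theta_\#e')$.
Since $[z_e]=b_e(z_e)$, we obtain the representative
\[
 \alpha_e\coloneqq b_e(\phi_\#e-\phi_{0\#}e)+\sum_{e'\subseteq\partial e}\pm(b_{e'}-b_e)(H\theta_\#e').
\]

Let $\ell_e\coloneqq\diam\widetilde U(e)+\diam\widetilde U_0(e)$.
By Lemma~\ref{lem_selection},
\[
 \Prob(\theta_\#e\ne0)\le C\ell_e^p,\qquad
 \Prob(\theta_\#e'\ne0)\le C\ell_e^{p-1},\qquad
 \Prob\bigl(i(x_{e'})\ne i(x_e)\bigr)\le C\diam e.
\]
By independence and Lemma~\ref{lem_homotopy},
\[
 \Exp\norm{\alpha_e}\le C\ell_e^p+C\bigl(1+\delta(x_e)\bigr)\ell_e^{p-1}\diam e.
\]
We sum over the simplices of $K^p$.
Comparing with Riemann sums and using Young's inequality, we get $\Exp\sum_e\norm{\alpha_e}\le C\int_{K^p}(1+\delta^p+\abs{\Deriv U}^p)$ for a fine enough subgrid.

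We fix a realisation with this bound, and insert bubbles of classes $-\alpha_e$ equivariantly in $\widetilde U|_L$.
The resulting map $v\colon K^p\to\cN$ equals $U$ on $K^{p-1}$ and satisfies the required estimate.
It is homotopic to $U_0|_{K^p}$, and thus has a Lipschitz extension to $K$.
\end{proof}

\section{Necessity of the rank condition}\label{sec_necessity}

In this section we assume neither \eqref{eq_connected} nor anything on the Nagata dimension.

\begin{proposition}\label{prop_obstruction}
Let $\cK$ be a finite connected $p$-dimensional simplicial complex with $(p-1)$-connected universal covering, such that $\pi_1(\cK)$ is bicombed and has rank greater than $p$.
Assume that there are continuous maps $\cK\to\cN\to\cK$ whose composition induces the identity on $\pi_1(\cK)$.
Then \eqref{eq_weak} fails whenever $m>p$.
\end{proposition}

The analytical ingredient is that a map with vanishing Jacobian needs a large energy to be close to the identity.
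Without the rate, this follows from the lower semicontinuity theorem of Celada and Dal Maso \cite{CDM}.
We use a truncation in the spirit of Fusco and Hutchinson \cite{FH}.

\begin{lemma}\label{lem_jacobian}
For every $n\ge2$ there is $c>0$ with the following property.
If $V\colon(0,1)^n\to\Rset^n$ is locally Lipschitz, if $\det\Deriv V=0$ almost everywhere and if $\abs{V(x)-x}\le2^{-k}$ on a set of measure at least $3/4$, with $k\in\Nset$, then
\[
 \int_{(0,1)^n}\bigl(1+\abs{\Deriv V}^{n-1}\bigr)\ge ck.
\]
\end{lemma}

\begin{proof}
We set $W(x)\coloneqq V(x)-x$ and $\Lambda\coloneqq1+\abs{\Deriv W}^{n-1}$.
We fix $\eta\in C^\infty_c((0,1)^n,[0,1])$ with $\int\eta\ge3/4$.
We also fix $\chi\in C^\infty_c(\Bset^n_2,[0,1])$ equal to $1$ on $\Bset^n_1$, and write $\chi_r\coloneqq\chi(\cdot/r)$.
Let $M_I$ denote the principal minor indexed by $I\subseteq\{1,\dotsc,n\}$.
Since $\det(\id+\Deriv W)=0$, we have for $r\ge2^{-k}$
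\begin{equation}\label{eq_minors}
 \frac12\le\int\eta\,\chi_r(W)=-\sum_{I\ne\emptyset}\int\eta\,\chi_r(W)\,M_I(\Deriv W).
\end{equation}

Let $\zeta_r$ be a primitive of $\chi_r$ in the first variable, with $\abs{\zeta_r}\le4r$.
Then
\[
 \chi_r(W)\,dW_1\wedge\dotsb\wedge dW_n=d\bigl(\zeta_r(W)\,dW_2\wedge\dotsb\wedge dW_n\bigr).
\]
Integrating by parts, we bound the term with $\#I=n$ by $Cr\int\Lambda$.

For $1\le\#I\le n-1$ we use the truncation $W_r\coloneqq\chi_r(W)W$, which satisfies $\abs{W_r}\le2r$ and $\abs{\Deriv W_r}\le C\abs{\Deriv W}$.
An integration by parts gives $\abs{\int\eta\,M_I(\Deriv W_r)}\le Cr\int\Lambda$.
The difference $\chi_r(W)M_I(\Deriv W)-M_I(\Deriv W_r)$ is bounded by $C\Lambda$, and it vanishes almost everywhere outside $\{r<\abs{W}<2r\}$.
Hence \eqref{eq_minors} yields
\[
 \frac12\le Cr\int\Lambda+C\int_{\{r<\abs{W}<2r\}}\Lambda.
\]
Summing over $r=2^{-1},\dotsc,2^{-k}$, we get $k\le C\int\Lambda$.
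\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_obstruction}]
Let $n\coloneqq p+1$.
We can assume that both maps are Lipschitz.
They lift to Lipschitz maps $I\colon\widetilde\cK\to X$ and $J\colon X\to\widetilde\cK$ such that $J\circ I$ is equivariant, and thus at bounded distance from the identity.
Let $Y$ be the bicombed space of $\pi_1(\cK)$, and let $j$ be a quasi-isometry from the vertices of $\widetilde\cK$ to $Y$.
Below, $C$ does not depend on the parameters $q$ and $L$.

Fix $q\in\Nset\setminus\{0\}$.
By \eqref{eq_rank}, for arbitrarily large integers $L\ge q$ there is a $C$-bi-Lipschitz map $f$ from the grid $\frac Lq\{0,\dotsc,q\}^n$ to $Y$.
We extend $f$ by straight simplices to a $C$-Lipschitz map on $[0,L]^n$.
We extend its inverse, coordinate by coordinate, to a $C$-Lipschitz map $\varphi\colon Y\to\Rset^n$.
Then $\abs{\varphi(f(x))-x}\le CL/q$ on $[0,L]^n$.

We send each integer point $x\in[0,L]^n$ to a vertex $w(x)$ of $\widetilde\cK$ such that $j(w(x))$ is at bounded distance from $f(x)$.
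Since $\widetilde\cK$ is $(p-1)$-connected and cocompact, $w$ extends face by face to a $C$-Lipschitz map on the $p$-dimensional skeleton of the unit grid (by the compactness argument of \cite[\S3]{VS}).
We extend $w$ homogeneously to each unit cube, and we let $u\colon(0,1)^n\to\cN$ be the projection of $\tilde u(x)\coloneqq I(w(Lx))$.
We have
\begin{equation}\label{eq_upper}
 \int_{(0,1)^n}\abs{\Deriv u}^p\le CL^p.
\end{equation}

Let $\hat\varphi\colon\widetilde\cK\to\Rset^n$ be affine on each simplex and equal to $\varphi\circ j$ at the vertices.
The map $\Gamma\coloneqq L^{-1}\hat\varphi\circ J\colon X\to\Rset^n$ is $C/L$-Lipschitz, and
\[
 \abs{\Gamma(\tilde u(x))-x}\le C/q\qquad\text{almost everywhere.}
\]
Since $\dim\cK<n$, the image of $\Gamma$ is negligible.
By the area formula, $\det\Deriv(\Gamma\circ\tilde v)=0$ almost everywhere for every smooth $\tilde v\colon(0,1)^n\to X$.

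Suppose that smooth maps $v_i$ converge to $u$ in measure with bounded energies.
By Lemma~\ref{lem_lifting}, along a subsequence suitable liftings $\tilde v_i$ converge to $\tilde u$.
Lemma~\ref{lem_jacobian} then applies to $\Gamma\circ\tilde v_i$ for large $i$, with $2^{-k}$ comparable to $1/q$.
We obtain
\begin{equation}\label{eq_lower}
 \Erel(u,(0,1)^n)\ge L^p\bigl(C^{-1}\log q-C\bigr).
\end{equation}

By Fubini's theorem and Fatou's lemma, \eqref{eq_upper} and \eqref{eq_lower} remain true for $u$ seen as a map on $(0,1)^m$ that is independent of the last $m-n$ variables.
Since $q$ is arbitrary and the cube is bi-Lipschitz equivalent to the ball, \eqref{eq_linear} holds for no constant $C$.
The nonlinear uniform boundedness principle \cite[Th.~9.6]{HangLinIII} (see also \cite{MVS,DVS}) states that \eqref{eq_weak} on $\Bset^m$ implies \eqref{eq_linear}.
There is therefore a map $u\in W^{1,p}(\Bset^m,\cN)\setminus H^{1,p}_W(\Bset^m,\cN)$.

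To reach a general $\cM$, we choose $a\in\Bset^m_{1/2}$ such that $\int\abs{\Deriv u(x)}^p\abs{x-a}^{1-m}\,dx<\infty$.
We extend $u$ to $1\le\abs{x}<2$ by $u\bigl(a+(2-\abs{x})(x/\abs{x}-a)\bigr)$.
This extension has finite energy and a constant trace on $\partial\Bset^m_2$.
Placing it in a chart and extending it by that constant, we get a map on $\cM$ that is not a weak limit of smooth maps.
\end{proof}

\begin{proof}[Proof of the necessity in Theorem~\ref{thm_single}]
Let $\cK$ be the $p$-dimensional skeleton of $\cN$.
It has the same fundamental group as $\cN$, and its universal covering is $(p-1)$-connected.
Let $\cN\to\cK'$ be the map given by the assumption.
By \eqref{eq_connected} and since $\dim\cK'=p$, the inverse of the induced isomorphism is induced by a map $\cK'\to\cK$.
Proposition~\ref{prop_obstruction} applies to the inclusion $\cK\subseteq\cN$ and to the composition $\cN\to\cK'\to\cK$.
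\end{proof}

\begin{proof}[Proof of the necessity in Theorem~\ref{thm_main}]
Since $G$ is of type $F_\infty$, it is the fundamental group of a finite $p$-dimensional simplicial complex $\cK'$ with $(p-1)$-connected universal covering.
We embed $\cK'$ in $\Rset^{2p+1}$, and we let $\cN$ be the boundary of a smooth regular neighbourhood.
By general position, the retraction $\cN\to\cK'$ induces isomorphisms on $\pi_1,\dotsc,\pi_{p-1}$.
Hence $\cN$ satisfies the assumptions of Theorem~\ref{thm_single}, and the weak approximation fails for this target when $\rank G>p$.
\end{proof}

\end{document}
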